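\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{problem}{The integral Riemann--Roch problem}

\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{subrem}{Remark}[equation]

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exam}[equation]{Example}
\newtheorem{variant}[equation]{Variant}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\oo}{\otimes}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Spec}{\operatorname{Spec}}
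\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}

\numberwithin{equation}{section}

\begin{document}

\title{Integral Riemann--Roch and co-operations for $kgl$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Grothendieck--Riemann--Roch formula with integer
coefficients in every characteristic, using the co-operations between
motivic cohomology and connective $K$-theory.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f:X\to Y$ be a projective morphism of relative dimension $d$ between
connected regular schemes. Write $\cT_f$ for its virtual tangent bundle and
$f_!$ for the direct image in $K$-theory. The Grothendieck--Riemann--Roch
formula
\begin{equation}\label{eq:GRR}
\ch_n(f_!x)=f_*\bigl[\ch(x)\Td(\cT_f)\bigr]_{n+d}
\end{equation}
has rational coefficients, so it gives no information about torsion. We show
that it remains true integrally once its denominators are cleared.

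To say this precisely, set
\[
T_m=\prod_{p\text{ prime}}p^{\lfloor m/(p-1)\rfloor},
\qquad\text{so that}\quad T_0,T_1,T_2,\ldots=1,2,12,24,720,\ldots
\]
Then $\ch_j=s_j/j!$ and $\Td_j=\ft_j/T_j$, where $s_0$ is the rank and the
other $s_j$ and $\ft_j$ are integral polynomials in the Chern classes. Let $x$
have rank $\rho$, let $n\ge1$, and put $m=n+d$. Multiplying \eqref{eq:GRR} by
an integer $D$ gives
\begin{equation}\label{eq:RRD}
\frac{D}{n!}\,s_n(f_!x)=f_*\Bigl(\frac{\rho D}{T_m}\,\ft_m(\cT_f)
+\sum_{j=1}^{m}\frac{D}{j!\,T_{m-j}}\,s_j(x)\,\ft_{m-j}(\cT_f)\Bigr).
\end{equation}
The right side is read as $0$ if $m<0$. When $D=T_{\max(m,n)}$, every fraction
in \eqref{eq:RRD} is an integer, so both sides make sense in the Chow group.

\begin{problem}
Let $X$ and $Y$ be smooth quasi-projective varieties over a field, and let
$x\in K_0(X)$. Does \eqref{eq:RRD} hold in $CH^n(Y)$ for $D=T_{\max(m,n)}$?
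\end{problem}

Pappas \cite{Pap} showed that it does in characteristic~0. His proof uses
resolution of singularities and weak factorization, and leaves the case of
characteristic $p$ open. Integral formulas had been found earlier for closed
immersions \cite{Jo}, for \'etale coverings \cite{FM}, and for families of
curves when $n=1$ (Mumford and Deligne; see \cite{De}).

\begin{thm}\label{thm:chow}
The answer is yes over every field. More generally, \eqref{eq:RRD} holds in
$CH_*(Y)$ for $D=T_{\max(m,n)}$ whenever $X$ and $Y$ are regular and
quasi-projective over a field or an excellent Dedekind domain.
\end{thm}

This follows from a statement about motivic cohomology, which has smaller
constants and includes higher $K$-theory. Elements of $K_i(X)$ have rank
$0$ when $i>0$, and conditions on $T_j$ with $j<0$ are to be ignored.

\begin{thm}\label{thm:main}
Let $f:X\to Y$ be any projective morphism of relative dimension $d$ between
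connected regular schemes, and let $x\in K_i(X)$ have rank $\rho$. Let $n\ge1$
and $m=n+d$.\\
(a) Formula \eqref{eq:RRD} holds in $H^{2n-i,n}(Y)$ for every integer $D$ such
that
\[
T_{n-1}\mid D,\qquad T_{m-1}\mid D,\qquad T_m\mid\rho D .
\]
(b) If $d\ge0$, these are exactly the integers $D$ which clear the
denominators of the universal polynomial $[\ch\cdot\Td]_m$ in rank $\rho$.
\end{thm}

\begin{subrem}
For smooth varieties in characteristic~0, the case $i=0$ can also be deduced
from Vishik's description of operations in algebraic cobordism \cite{Vi}. We
know of no earlier proof in positive or mixed characteristic, or for $i>0$.
For $d<0$ we make no claim that the constant $T_{n-1}$ is best possible.
\end{subrem}

For $d\ge0$, it follows that every integral polynomial identity implied by
\eqref{eq:GRR} holds integrally (Corollary \ref{cor:complete}). We also obtain
an integral form of the Baum--Fulton--MacPherson theorem for singular
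varieties (Theorem \ref{thm:singular}). It extends Haution's integrality
theorem for the homological Chern character \cite{Ha} to all codimensions over
every field (Corollary \ref{cor:haution}).

Like Pelaez and Weibel \cite{PW}, we study co-operations. They present $KGL$ in terms
of $\Proj^\infty$, whose homology is free over any base. This reduces the
co-operations $E\wedge KGL$ to algebra in a subring of $\Q[t,1/t]$, provided
that $E$ has a periodic multiplicative group law. For $E=H\Z$ the smash product
is rational, which is why \eqref{eq:GRR} loses the torsion. We work
with the effective cover $kgl=f_0KGL$, presented in terms of
$MGL$. The analogue of their ring of numerical polynomials is
\[
A=\bigoplus\nolimits_{m\ge0}\Z\cdot u^m/T_m\ \subset\ \Q[u].
\]
We show that $A$ is the quotient of $H_*(MU)$ by a regular sequence whose terms
divide the relations defining $kgl$. This makes $H\Z\oo A$ an $MGL$-module and
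a summand of $H\Z\wedge kgl$, and it yields an $MGL$-linear map
\begin{equation}\label{eq:theta}
\theta:kgl\longrightarrow H\Z\oo A .
\end{equation}
Being $MGL$-linear, $\theta$ commutes with Gysin maps, and Theorem
\ref{thm:main} is this statement written in coordinates.

In topology, integral Chern character classes with denominators $T_m$ are due
to Adams \cite{Ad61}. The presentation of $kgl$ is due to Spitzweck
\cite{Sp10}. It depends on the Hopkins--Morel isomorphism, which Bachmann and
Hopkins have recently proved over every base \cite{BH}. We use their preprint,
and the preprint \cite{BEM}, only in mixed characteristic. Over fields they are
replaced in Variant \ref{variant:fields} by a specialization argument of
Frankland and Spitzweck \cite{FS}, which Primozic \cite{Pr} had applied to
Steenrod operations.

Sections \ref{sec:todd} and \ref{sec:regular} contain the algebra of the ring
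$A$. Section \ref{sec:gysin} recalls Gysin maps, and Section \ref{sec:N}
computes them for $H\Z\oo A$. We construct \eqref{eq:theta} in Section
\ref{sec:kgl} and identify its components in Section \ref{sec:newton}. Theorem
\ref{thm:main} is proved in Section \ref{sec:RR}, and the results on Chow
groups in Section \ref{sec:chow}.

\begin{notation}
Schemes are Noetherian, separated and finite-dimensional. A morphism $X\to Y$
is projective if it factors through a closed immersion into some $\Proj^N_Y$.
Motivic spectra are defined over $\Spec\Z$ unless we say otherwise, and are
pulled back to other schemes; thus
$E^{a,w}(X)=[\mathbf{1}_X,\Sigma^{a,w}E_X]$. We write $H\Z$ for Spitzweck's
$E_\infty$ ring spectrum \cite{Sp18} and $H^{a,w}$ for its cohomology. On smooth
schemes over a field or a Dedekind domain this is the usual motivic
cohomology. As in \cite{PW}, if $R$ is a free graded abelian group with a basis
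in degrees $d_i$, then $H\Z\oo R$ is the sum of the $\Sigma^{2d_i,d_i}H\Z$.
\end{notation}

\section{The Todd ring}\label{sec:todd}

Let $\Z[b]=\Z[b_1,b_2,\ldots]$ with $\deg b_i=i$, and put
$b(t)=t+\sum_{i\ge1}b_it^{i+1}$.

\begin{defn}
Let $\phi:\Z[b]\to\Q[u]$ be the graded ring map sending the series $b(t)$ to
$(1-e^{-ut})/u$; that is, $\phi(b_i)=(-u)^i/(i+1)!$. The {\it Todd ring} $A$ is
the image of $\phi$.
\end{defn}

The next two lemmas are classical.

\begin{lem}\label{lem:A}
The group $A_m$ is generated by $u^m/T_m$.
\end{lem}

\begin{proof}
It is generated by the elements $u^m/\prod_k(i_k+1)!$ with $\sum i_k=m$. Since
the $p$-adic valuation of $(i+1)!$ is at most $i/(p-1)$, each of these
denominators divides $T_m$. For a given $p$, the full power of $p$ in $T_m$ is
attained when $\lfloor m/(p-1)\rfloor$ of the $i_k$ are equal to $p-1$.
\end{proof}

In particular $u\in A$. Since $A$ is a ring containing $u^{j-1}/j!$, we have
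\begin{equation}\label{eq:div}
T_iT_j\mid T_{i+j},\qquad\text{and}\qquad j!\mid T_{j-1}\ \text{ for }j\ge1 .
\end{equation}

For a bundle $V$ with Chern roots $t_k$, set $\Td_b(V)=\prod t_k/b(t_k)$. This
is a series in the Chern classes with coefficients in $\Z[b]$, and it extends
multiplicatively to virtual bundles. Applying $\phi$ to the coefficients gives
\begin{equation}\label{eq:Tdu}
\Td_u(V)=\prod_k\frac{ut_k}{1-e^{-ut_k}}=\sum_{j\ge0}\ft_j(V)\oo\frac{u^j}{T_j}.
\end{equation}

\begin{lem}\label{lem:primitive}
The coefficients of $\ft_j$ are integers with no common factor.
\end{lem}

\begin{proof}
Write $t/b(t)=1+\sum b'_it^i$; the $b_i'$ generate the ring $\Z[b]$. Expand the
degree $j$ part of $\Td_b$ in monomial symmetric functions, which are a
$\Z$-basis of the Chern polynomials of degree $j$. The coefficients are the
monomials of degree $j$ in the $b'_i$, and their images under $\phi$ generate
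$A_j$.
\end{proof}

\begin{lem}\label{lem:denominator}
Fix $m\ge1$ and a rank $\rho$, and regard $D\,[\ch(x)\Td(V)]_m$ as a
polynomial in the Chern classes of $x$ and $V$. Its coefficients are integers
if and only if $T_{m-1}\mid D$ and $T_m\mid\rho D$. For the least such $D>0$,
they have no common factor.
\end{lem}

\begin{proof}
The terms of degree $0$ and $1$ in the Chern classes of $x$ are
\[
(\rho D/T_m)\,\ft_m(V)\qquad\text{and}\qquad (D/T_{m-1})\,c_1(x)\,\ft_{m-1}(V).
\]
So the conditions are necessary, by Lemma \ref{lem:primitive}. They are
sufficient because $j!\,T_{m-j}$ divides $T_{m-1}$ for $1\le j\le m$, by
\eqref{eq:div}. If a prime $p$ divides all the coefficients, then it divides
$D/T_{m-1}$, and $D/p$ also clears the denominators.
\end{proof}

\begin{rmk}
Inverting $u$ gives $A[1/u]=\Q[u,1/u]$. This corresponds to the fact that
$H\Z\wedge KGL$ is rational, and explains why we work with $kgl$.
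\end{rmk}

\section{A regular sequence}\label{sec:regular}

Let $L$ be the Lazard ring, and let $h:L\to\Z[b]$ classify the formal group law
$b(b^{-1}(s)+b^{-1}(t))$. Put $\mu_i=p$ if $i+1$ is a power of a prime $p$, and
$\mu_i=1$ otherwise. In this section $\equiv$ denotes congruence modulo
decomposables. Lazard's theorem \cite[II.7]{Ad74} says that there are elements
$a_i\in L_i$ with $h(a_i)\equiv\pm\mu_ib_i$, and that $L$ is the polynomial
ring on any such family. The composite $\phi h$ classifies $s+t-ust$, so its
image is $\Z[u]$.

For $i\ge2$, put $\lambda_i=p$ if $i+1=p^r$ with $r\ge2$, and $\lambda_i=1$
otherwise.

\begin{lem}\label{lem:generators}
The generators $a_i$ can be chosen so that $h(a_1)=-2b_1$ and, for all $i\ge2$,
\[
\phi h(a_i)=0,\qquad h(a_i)\equiv\mu_ib_i,\qquad h(a_i)\in\lambda_i\,\Z[b].
\]
\end{lem}

\begin{proof}
Let $-a_1$ be the coefficient of $st$ in the universal law. Then
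$h(a_1)=-2b_1$ and $\phi h(a_1)=u$. For $i\ge2$, choose $a\in L_i$ with
$h(a)\equiv\mu_ib_i$. If $\lambda_i=1$, take $a_i=a-ca_1^i$, where
$\phi h(a)=cu^i$.

For a prime $p$, let $v_r\in L$ be the coefficient of $t^{p^r}$ in the
universal $p$-series. The image of this series under $h$ is
$b(p\,b^{-1}(t))$, and its image under $\phi h$ is $(1-(1-ut)^p)/u$. Hence, with
$i=p^r-1$,
\begin{equation}\label{eq:v}
h(v_r)\in p\,\Z[b],\qquad h(v_r)\equiv(p^{i+1}-p)\,b_i,\qquad
\phi h(v_1)=(-u)^{p-1}.
\end{equation}
Now let $r\ge2$, and take $a_i=p^ia-v_r-c\,v_1^{\,i/(p-1)}$, with the integer $c$
chosen so that $\phi h(a_i)=0$. The last term is decomposable, so
$h(a_i)\equiv pb_i$. All three terms map into $p\,\Z[b]$.
\end{proof}

We fix these generators, and define
\[
z_i=h(a_i)/\lambda_i\in\Z[b],\qquad i\ge2 .
\]
Then $\phi(z_i)=0$. If $i+1$ is not prime then $z_i\equiv b_i$, while
$z_{p-1}\equiv p\,b_{p-1}$ for each odd prime $p$. Set $R_1=\Z[b]$ and
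$R_k=\Z[b]/(z_2,\ldots,z_k)$.

\begin{thm}\label{thm:regular}
(a) Each $R_k$ is a free abelian group, and multiplication by $z_{k+1}$ on
$R_k$ is a split injection of abelian groups.\\
(b) The map $\phi$ induces an isomorphism $\Z[b]/(z_2,z_3,\ldots)\cong A$.
\end{thm}

\begin{proof}
We first show that, for every field $F$, the sequence $z_2,z_3,\ldots$ is
regular in $F[b]$ and the quotient has dimension one in each degree.

If $F$ has characteristic $0$ or $2$, then $b_1,z_2,z_3,\ldots$ are polynomial
generators of $F[b]$, and the claim is clear. If $F$ has odd characteristic
$p$, then $b_1$, $b_{p-1}$ and the $z_i$ with $i\ne p-1$ are polynomial
generators. The element $z_{p-1}$ is decomposable in $F[b]$, so it equals
$c\,b_1^{p-1}$ modulo $(z_2,\ldots,z_{p-2})$, for some $c\in F$. By
\eqref{eq:v}, $v_1-a_1^{p-1}$ lies in the kernel $(a_2,a_3,\ldots)$ of
$\phi h$, and $h(v_1)=0$ in $F[b]$. Therefore $(2b_1)^{p-1}$ lies in the ideal
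$(z_2,\ldots,z_{p-1})$ of $F[b]$, which forces $c\ne0$. So the sequence is
regular, with quotient $F[b_1,b_{p-1}]/(b_1^{p-1})$. This proves the claim.

A map of finitely generated free abelian groups which is injective over every
field is split injective, with free cokernel. Applying this in each degree
gives (a), by induction on $k$. It also shows that $\Z[b]/(z_2,z_3,\ldots)$ is
free of rank one in each degree. As it maps onto $A$, (b) follows.
\end{proof}

\section{Oriented motivic spectra}\label{sec:gysin}

This section collects known results. Let $f:X\to Y$ be a projective morphism of
relative dimension $d$ between regular schemes. It is a local complete
intersection, so it has a fundamental class in $MGL$; see \cite{Dg2},
\cite{DJK} and \cite{Na}. This class has the following properties.

\begin{enumerate}[(G1)]
\item For every $MGL$-module $M$ there is a Gysin map
\[
f_*^M:M^{a,w}(X)\to M^{a-2d,w-d}(Y),
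\]
natural in $M$. A module structure in the homotopy category suffices. In
particular every oriented ring spectrum $E$ has Gysin maps, and they are
$E^{*,*}(Y)$-linear. We write $f_*$ for $f_*^{H\Z}$.
\item Let $E$ have two orientations, related by $c_1'=g(c_1)$ for a series
$g(t)=t+\cdots$. Then their Gysin maps satisfy
$f'_*(y)=f_*^E(y\cdot\Td_g(\cT_f))$. Here $\Td_g$ is the multiplicative class
whose value on a line bundle is $c_1/g(c_1)$. For smooth varieties this is due
to Panin and Smirnov \cite{Pan}.
\item Let $\beta\in\pi_{2,1}KGL$ be the Bott element, and orient $KGL$ by
$c_1(\mathcal L)=\beta^{-1}(1-[\mathcal L^\vee])$. Then
$f_*^{KGL}(x)=\beta^d f_!x$ for $x\in K_i(X)=KGL^{-i,0}(X)$; see \cite{Dg1}.
\end{enumerate}
The formal group law in (G3) is $s+t-\beta st$. So the orientation
$MGL\to KGL$ sends $a_1$ to $\beta$, and $a_i$ to $0$ for $i\ge2$. We also write
$\beta$ for multiplication by $a_1$ on any $MGL$-module.

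Let $B$ be the $E_\infty$ ring spectrum $H\Z\wedge MGL$. By \cite[\S6]{NSO},
there are classes $b_i\in\pi_{2i,i}B$ whose monomials give an isomorphism of
$H\Z$-modules
\begin{equation}\label{eq:B}
H\Z\oo\Z[b]\cong B.
\end{equation}
Moreover, the two orientations of $B$ are related by $c_1^{MGL}=b(c_1)$, and
$L\to\pi_{*,*}B$ is given by $h$. Under \eqref{eq:B}, the Gysin map for the
orientation coming from $H\Z$ is $f_*\oo1$, by (G1). So by (G2), the Gysin map
of the $MGL$-module $B$ is
\begin{equation}\label{eq:gysinB}
f_*^B(y)=(f_*\oo1)\bigl(y\cdot\Td_b(\cT_f)\bigr),
\qquad y\in H^{*,*}(X)\oo\Z[b].
\end{equation}

\section{The spectrum $H\Z\oo A$}\label{sec:N}

Let $E$ be an $E_\infty$ ring spectrum. For $z\in\pi_{2i,i}E$, let $E/z$ be the
cofiber of the $E$-module map $z:\Sigma^{2i,i}E\to E$. The quotient of $E$ by a
finite sequence of elements is the smash product over $E$ of these cofibers,
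and the quotient by an infinite sequence is the colimit of the finite
quotients.

\begin{defn}
Let $N$ be the $B$-module $B/(z_2,z_3,\ldots)$.
\end{defn}

\begin{prop}\label{prop:N}
For every scheme $X$ and every compact $W$ in $\SH(X)$, there is a natural
isomorphism $N^{*,*}(W)\cong H^{*,*}(W)\oo A$, under which $B\to N$ induces
$1\oo\phi$. In particular, $N\cong H\Z\oo A$ as an $H\Z$-module, and $B\to N$
has an $H\Z$-linear section.
\end{prop}

\begin{proof}
Let $N_k=B/(z_2,\ldots,z_k)$. We claim that $B\to N_k$ identifies
$N_k^{*,*}(W)$ with $H^{*,*}(W)\oo R_k$. For $k=1$ this is \eqref{eq:B}. If it
holds for $k$, then $z_{k+1}$ acts injectively on $N_k^{*,*}(W)$ by Theorem
\ref{thm:regular}(a). The cofibration sequence
\[
\Sigma^{2k+2,k+1}N_k\xrightarrow{\,z_{k+1}\,}N_k\longrightarrow N_{k+1}
\]
then gives the claim for $k+1$. Now pass to the colimit, using the compactness
of $W$ and Theorem \ref{thm:regular}(b).

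Finally, lift the basis $u^m/T_m$ of $A$ to $\Z[b]$. This gives a map
$H\Z\oo A\to B$. Its composite with $B\to N$ is an isomorphism on all compact
$W$, so it is an isomorphism.
\end{proof}

\begin{cor}\label{cor:gysinN}
The Gysin map of the $MGL$-module $N$ is
\[
f_*^N(y)=(f_*\oo1)\bigl(y\cdot\Td_u(\cT_f)\bigr),\qquad y\in H^{*,*}(X)\oo A,
\]
and $\beta$ acts on $H^{*,*}(X)\oo A$ as multiplication by $u$.
\end{cor}

\begin{proof}
The map $B\to N$ is $MGL$-linear and surjective on cohomology. Apply $1\oo\phi$
to \eqref{eq:gysinB}, and recall that $\phi h(a_1)=u$.
\end{proof}

\section{$H\Z\wedge kgl$}\label{sec:kgl}

Let $kgl=f_0KGL$ be the effective cover of $KGL$ over $\Spec\Z$. It is an
$MGL$-module, and the orientation of $KGL$ lifts to a map $MGL\to kgl$. We
quote three results.

\begin{enumerate}[(K1)]
\item The orientation of $KGL$ extends to an isomorphism of $MGL$-modules
$MGL/(a_2,a_3,\ldots)[1/\beta]\cong KGL$; see \cite[\S5]{Sp10}.
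\item The Hopkins--Morel map $MGL/(a_1,a_2,\ldots)\to H\Z$ is an isomorphism.
This is proved over $\Q$ in \cite{Ho}, and over $\Z$ in \cite{BH}.
\item For every scheme $X$, we have $H^{a,w}(X)=0$ if $w<0$, or if $w=0$ and
$a<0$; and $H^{0,0}(X)=\Z$ if $X$ is connected. For regular schemes over a field
this follows from the smooth case by Popescu's theorem. In general it is proved
in \cite{BEM}, where $H\Z_X$ is identified with the zero slice of the sphere and
its weight zero part with cdh cohomology.
\end{enumerate}

\begin{rmk}
Statement (K2) does not depend on the choice of generators of $L$. It can be
checked over fields. There, if it holds for one choice, then the slices of $MGL$
form the $L$-module $H\Z\oo L$, and $f_qMGL$ is $q$-connective \cite{Sp10, Ho}.
For any other choice, the quotient $\Lambda$ therefore has $H\Z$ as its only
slice. Hence $f_1\Lambda\cong f_q\Lambda$ is $q$-connective for every $q\ge1$,
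and so it vanishes.
\end{rmk}

\begin{lem}[Spitzweck \cite{Sp10}]\label{lem:kgl}
There is an isomorphism of $MGL$-modules $MGL/(a_2,a_3,\ldots)\cong kgl$ under
$MGL$. Consequently $kgl[1/\beta]\cong KGL$, and there is a cofibration sequence
\begin{equation}\label{eq:cofiber}
\Sigma^{2,1}kgl\xrightarrow{\ \beta\ }kgl\longrightarrow H\Z .
\end{equation}
\end{lem}

\begin{proof}
The quotient $Q=MGL/(a_2,a_3,\ldots)$ is effective. By (K1) and (K2), the
cofiber of $Q\to KGL$ is a sequential colimit of extensions of the spectra
$\Sigma^{-2j,-j}H\Z$ with $j\ge1$. These are killed by $f_0$, which commutes
with colimits. Hence $Q\cong f_0KGL$.
\end{proof}

\begin{thm}\label{thm:theta}
The map $B\to N$ factors through a $B$-linear map $H\Z\wedge kgl\to N$. Hence
$H\Z\oo A$ is a direct summand of $H\Z\wedge kgl$, and there is a map of
$MGL$-modules
\[
\theta:kgl\longrightarrow N
\]
whose restriction to $MGL$ is the composite $MGL\to B\to N$.
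\end{thm}

\begin{proof}
By Lemma \ref{lem:kgl},
\[
H\Z\wedge kgl\cong B\wedge_{MGL}kgl\cong B/(\lambda_2z_2,\lambda_3z_3,\ldots).
\]
For each $i$, multiplication by $\lambda_i$ on $\Sigma^{2i,i}B$ and the identity
of $B$ induce a map of cofibers $B/\lambda_iz_i\to B/z_i$. It is $B$-linear and
compatible with the maps from $B$. Smashing these maps together over $B$ and
passing to the colimit gives the required map to $N$. It has a section by
Proposition \ref{prop:N}. Let $\theta$ be its composite with
$kgl\to H\Z\wedge kgl$.
\end{proof}

From now on, we use only \eqref{eq:cofiber}, the isomorphism
$kgl[1/\beta]\cong KGL$, (K3), and the stated properties of $\theta$.

\begin{variant}\label{variant:fields}
For schemes over a field we may replace $\Spec\Z$ by the prime field, and then
\cite{BH} is not needed. Over $\Q$ nothing changes. Over $\F_p$, the sequence
\eqref{eq:cofiber} for $kgl=f_0KGL$ is Levine's computation of the zero slice of
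$KGL$ \cite{Le}, and $kgl[1/\beta]\cong KGL$ because the slice filtration is
exhaustive. It remains to construct $\theta$ over $\F_p$.

Let $i$ and $j$ be the inclusions of the closed and generic points of
$\Spec\Z_{(p)}$. Let $k$ be the very effective cover of $KGL$ over $\Z_{(p)}$; it
is an $MGL$-module under $MGL$. By \cite{Ba}, both $i^*k$ and $j^*k$ are the
spectrum $kgl$ of the corresponding field. By \cite{FS}, there is an isomorphism
of $H\Z$-modules $i^!H\Z\cong\Sigma^{-2,-1}H\Z$. The first map in the
localization sequence
\[
i^!H\Z\to H\Z\to i^*j_*j^*H\Z
\]
is thus an element of $H^{2,1}(\Spec\F_p)=0$, so the second map has an
$H\Z$-linear retraction. Since $N$ is a sum of suspensions of $H\Z$ and $j_*$
commutes with sums, the $B$-linear map $N\wedge_{H\Z}j_*j^*H\Z\to j_*j^*N$ is an
isomorphism. We define $\theta$ over $\F_p$ to be the composite
\[
i^*k\to i^*j_*j^*k\xrightarrow{\ \theta_\Q\ }i^*j_*j^*N
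\cong i^*N\wedge_{H\Z}i^*j_*j^*H\Z\to i^*N,
\]
where the last map is induced by the retraction. Each map is $MGL$-linear. The
composite $MGL\to i^*j_*j^*N$ factors through the canonical map $MGL\to i^*N$,
so $\theta$ restricts to that map.
\end{variant}

\section{Newton classes}\label{sec:newton}

Let $X$ be regular and connected, and let $i\ge0$. An element $x\in K_i(X)$ is
represented by a pointed map $S^i\to\Z\times BGL$ of motivic spaces over $X$
\cite{MV}. By definition, $s_n(x)\in H^{2n-i,n}(X)$ is the pullback of the
universal Newton class. It is additive in $x$. For $i>0$ we have $s_0(x)=0$ and
$s_n(x)=(-1)^{n-1}n\,c_n(x)$.

For each $w$, mapping to $KGL$ and multiplying by $\beta^w$ defines
\[
\iota:kgl^{2w-i,w}(X)\longrightarrow K_i(X),\qquad\text{with}\quad
\iota(\beta y)=\iota(y).
\]

\begin{lem}\label{lem:iota}
The map $\iota$ is bijective for $w\le0$, and injective for $w=1$.
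\end{lem}

\begin{proof}
By \eqref{eq:cofiber} there is an exact sequence
\[
H^{a-1,w}(X)\to kgl^{a+2,w+1}(X)\xrightarrow{\ \beta\ }kgl^{a,w}(X)\to H^{a,w}(X).
\]
By (K3), $\beta$ is bijective for $w<0$, and injective for $w=0$ and $a\le0$.
The colimit along $\beta$ is $KGL$-cohomology.
\end{proof}

\begin{prop}\label{prop:newton}
For $w=1$, the image of $\iota$ consists of the elements of rank~$0$. For every
$w\le1$ and $y\in kgl^{2w-i,w}(X)$ we have
\[
\theta(y)=\sum_{n\ge\max(w,0)}s_n(\iota y)\oo\frac{u^{n-w}}{n!}
\qquad\text{in }H^{*,*}(X)\oo A .
\]
\end{prop}

\begin{proof}
The coefficients lie in $A$ by \eqref{eq:div}. We begin with $w=0$, working
over the base. Since suspension spectra are effective, the tautological class
of $\Z\times BGL$ lifts uniquely to a reduced class
$\xi\in kgl^{0,0}(\Z\times BGL)$. By Lemma \ref{lem:iota}, every $y$ is a
pullback of $\xi$. So it suffices to prove the formula for $\xi$, one component
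$A_n$ at a time. Now $H^{2*,*}(BGL)=\Z[c_1,c_2,\ldots]$ is detected on finite
Grassmannians, so we may assume that $i=0$ and that $X$ is a Grassmannian. Both
sides are additive, so the splitting principle reduces us to
$y=[\mathcal L^\vee]$ for a line bundle $\mathcal L$. This class is the image of
$1-a_1c_1^{MGL}(\mathcal L)\in MGL^{0,0}(X)$. With $t=c_1(\mathcal L)$, Theorem
\ref{thm:theta} gives
\[
\theta(y)=(1\oo\phi)\bigl(1-h(a_1)b(t)\bigr)=e^{-ut}
=\sum s_n(\mathcal L^\vee)\oo u^n/n!.
\]

The case $w<0$ follows, because $\theta(\beta y)=u\,\theta(y)$ and every class
of negative weight is divisible by $\beta$.

Finally let $w=1$. The reduced group $H^{0,0}(BGL)$ vanishes. So by
\eqref{eq:cofiber}, the restriction of $\xi$ to the component $\{0\}\times BGL$
is $\beta\xi'$ for some reduced class $\xi'$. The formula for $\xi'$ becomes
true after multiplication by $u$. As $H^{2*,*}(BGL)$ is torsionfree, it is
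true. If $x\in K_i(X)$ has rank $0$, then pulling back $\xi'$ gives a class $y$
with $\iota y=x$ for which the formula holds. Conversely, let $y$ be any class
of weight~$1$. The rank of $\iota y$ is the $A_0$-component of
$\theta(\beta y)=u\,\theta(y)$, which is zero. By the injectivity in Lemma
\ref{lem:iota}, $y$ is one of the classes just considered.
\end{proof}

\section{The Riemann--Roch formula}\label{sec:RR}

We keep the notation of Theorem \ref{thm:main}.

\begin{prop}\label{prop:RR}
Let $r=0$, or let $r=1$ and assume that $x$ has rank $0$. Then \eqref{eq:RRD}
holds for $D=T_e$, where $e=\max(n-1,m-r)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:iota} and Proposition \ref{prop:newton}, $x=\iota y$ for some
$y\in kgl^{2r-i,r}(X)$. The class $f_*^{kgl}(y)$ has weight $r-d$. Put
$w=\min(1,r-d)$, so that $e=n-w$, and set
\[
y'=\beta^{\,r-d-w}f_*^{kgl}(y)\in kgl^{2w-i,w}(Y).
\]
By (G1) and (G3), $\iota y'=f_!x$. Since $\theta$ is $MGL$-linear, (G1) and
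Corollary \ref{cor:gysinN} give
\begin{equation}\label{eq:master}
\theta(y')=u^{\,r-d-w}\,(f_*\oo1)\bigl(\theta(y)\cdot\Td_u(\cT_f)\bigr).
\end{equation}
Both $y$ and $y'$ have weight at most $1$, so Proposition \ref{prop:newton}
applies to them. Using \eqref{eq:Tdu}, the component of \eqref{eq:master} in
$H^{2n-i,n}(Y)\oo A_e$ is
\[
s_n(f_!x)\oo\frac{u^e}{n!}
=\sum_{j=r}^{m}f_*\bigl(s_j(x)\,\ft_{m-j}(\cT_f)\bigr)\oo\frac{u^e}{j!\,T_{m-j}} .
\]
By Lemma \ref{lem:A}, $A_e$ is free on $u^e/T_e$. Taking the coefficient of this
generator gives \eqref{eq:RRD} with $D=T_e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $x=\rho\,[\cO_X]+x_0$, where $x_0$ has rank $0$; if $i>0$ then $x=x_0$.
By hypothesis, $\rho D$ is a multiple of $T_{\max(n-1,m)}$ and $D$ is a multiple
of $T_{\max(n-1,m-1)}$. So Proposition \ref{prop:RR} gives \eqref{eq:RRD} for
$[\cO_X]$ with the constant $\rho D$, and for $x_0$ with the constant $D$. The
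sum of these two formulas is (a).

If $d\ge0$ then $T_{n-1}$ divides $T_{m-1}$, so (b) is Lemma
\ref{lem:denominator}.
\end{proof}

\begin{subrem}
For smooth varieties, we may multiply \eqref{eq:master} by $\Td_u(\cT_Y)$ and
use the projection formula before taking components. This gives the version of
the formula with $\cT_Y$ on the left and $\cT_X$ on the right.
\end{subrem}

\begin{exam}
Take $n=1$, and write $c_j$ for $c_j(\cT_f)$. For $d=1$ and a line bundle
$\mathcal L$ with first Chern class $\ell$, we recover the formulas of Mumford
and Deligne:
\[
12\,c_1(f_!\cO)=f_*(c_1^2+c_2),\qquad
2\,c_1\bigl(f_!(\mathcal L-\cO)\bigr)=f_*(\ell^2+\ell c_1).
\]
For $d=2$ we obtain
\begin{gather*}
24\,c_1(f_!\cO)=f_*(c_1c_2),\\
12\,c_1\bigl(f_!(\mathcal L-\cO)\bigr)
=f_*\bigl(2\ell^3+3\ell^2c_1+\ell(c_1^2+c_2)\bigr).
\end{gather*}
\end{exam}

Fix $d\ge0$ and $\rho$. Let $P$ be the polynomial ring over $\Z$ on variables
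$\gamma_n$ ($n\ge1$) and $\kappa_\nu$, where $\nu$ runs over the monomials of
degree $>d$ in the Chern classes of $x$ and $\cT_f$. Each $f$ of relative
dimension $d$ and each $x\in K_0(X)$ of rank $\rho$ determine a ring map
\[
P\to H^{2*,*}(Y),\qquad \gamma_n\mapsto c_n(f_!x),\quad \kappa_\nu\mapsto f_*(\nu).
\]
The formulas \eqref{eq:GRR} for $n\ge1$ generate an ideal $J$ of $P\oo\Q$.

\begin{cor}\label{cor:complete}
Every element of $P\cap J$ maps to zero in $H^{2*,*}(Y)$.
\end{cor}

\begin{proof}
Let $g_n\in P$ be the difference of the two sides of \eqref{eq:RRD}, for the
least $D>0$ allowed by Theorem \ref{thm:main}. The $g_n$ map to zero, and they
generate $J$. By Lemma \ref{lem:denominator}, $g_n$ is the sum of a polynomial
in the $\gamma_j$ and a primitive linear form in the $\kappa_\nu$ with
$\deg\nu=n+d$. After an invertible linear change of these $\kappa_\nu$, the
relation $g_n$ eliminates one of them. Hence $P/(g_1,g_2,\ldots)$ is a
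polynomial ring over $\Z$. It is torsionfree, so $P\cap J=(g_1,g_2,\ldots)$.
\end{proof}

\section{Chow groups}\label{sec:chow}

Let $S$ be the spectrum of a field or of an excellent Dedekind domain.
Dimensions are taken relative to $S$, as in \cite[20.1]{Fu}. For a
quasi-projective $S$-scheme $g:Z\to S$, Borel--Moore homology is defined by
\[
E^{\BM}_{a,w}(Z)=[\Sigma^{a,w}g_!\mathbf{1}_Z,E_S];
\]
see \cite{Dg2, DJK}. It has proper direct images, localization sequences and cap
products. A regular $Z$ of pure dimension $q$ has a fundamental class $[Z]_E$
of bidegree $(2q,q)$, for each oriented $E$. Capping with fundamental classes
turns Gysin maps into proper direct images. The analogue of (G2) says that the
image of $[Z]_{MGL}$ in $B^{\BM}_{*,*}(Z)$ is $\Td_b(\cT_Z)\cap[Z]_{H\Z}$, where
$\cT_Z$ is the virtual tangent bundle over $S$.

The following comparison is well known over a field. We recall the argument,
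since we also need it over a Dedekind domain.

\begin{lem}\label{lem:chow}
We have $H^{\BM}_{a,w}(Z)=0$ for $w>\dim Z$. There are isomorphisms
$H^{\BM}_{2w,w}(Z)\cong CH_w(Z)$, compatible with proper direct images, Chern
classes, and the fundamental classes of regular schemes.
\end{lem}

\begin{proof}
Let $z\in Z$ be a point whose closure has dimension $q$, and let $U$ run over
the dense regular open subsets of this closure. Capping with $[U]$ gives an
isomorphism
\[
H^{2q-a,q-w}(k(z))\cong\varinjlim\nolimits_U H^{\BM}_{a,w}(U).
\]
This is purity, which holds for regular schemes over a field \cite{Dg1} and for
the inclusion of a closed point of $S$ \cite{Sp18, FS}. For a field,
$H^{a,w}$ vanishes when $w<0$ or $a>w$. So the niveau spectral sequence gives
the first assertion, and an exact sequence
\[
\bigoplus_{\dim z=w+1}k(z)^\times\xrightarrow{\ \partial\ }
\bigoplus_{\dim z=w}\Z\longrightarrow H^{\BM}_{2w,w}(Z)\longrightarrow0 .
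\]

Direct images of cycles are computed at generic points. The Gysin map of a
finite field extension sends $1$ to the degree $e$: we may assume that the
extension is simple, and a closed point of $\Proj^1$ of degree $e$ has class
$c_1(\cO(e))$. So direct images agree with the usual ones on cycles.

It follows that $\partial(\varphi)$, for a rational function $\varphi$ on an
integral subscheme $W$, may be computed on the normalization of $W$, at its
points of codimension one. The same applies to $c_1(\mathcal L)\cap[W]$, once a
rational section is used to refine $c_1(\mathcal L)$ to a class with supports.
The local rings at these points are discrete valuation rings. There the class of
the closed point is the refined first Chern class of its divisor, and it is also
the boundary of a uniformizer, up to a universal sign. So $\partial$ is the
divisor map up to sign, and $c_1$ acts as in \cite{Fu}. Higher Chern classes
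reduce to this case by the projection formula, because every cycle class is a
direct image from the flag bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chow}]
The integer $D=T_{\max(m,n)}$ satisfies the conditions of Theorem
\ref{thm:main}(a). Cap the resulting formula with $[Y]$, and apply Lemma
\ref{lem:chow}.
\end{proof}

The same proof applies to every $D$ allowed by Theorem \ref{thm:main}.

\medskip
Now let $S$ be the spectrum of any field. We write
$\tau_j:G_0(Z)\to CH_j(Z)\oo\Q$ for the components of the Riemann--Roch
transformation of Baum, Fulton and MacPherson \cite[18.3]{Fu}. It commutes with
proper direct images, and $\tau(x)=\ch(x)\Td(\cT_Z)\cap[Z]$ when $Z$ is regular
and quasi-projective.

\begin{thm}\label{thm:singular}
Fix $r\ge j\ge0$. For quasi-projective $S$-schemes $Z$ of dimension at most $r$,
there are homomorphisms $\tau_j^r:G_0(Z)\to CH_j(Z)$ such that:\\
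(a) they commute with proper direct images;\\
(b) if $Z$ is regular of pure dimension $q$, then
$\tau^r_j(x)=\bigl(T_{r-j}[\ch(x)\Td(\cT_Z)]_{q-j}\bigr)\cap[Z]$;\\
(c) the image of $\tau_j^r(x)$ in $CH_j(Z)\oo\Q$ is $T_{r-j}\,\tau_j(x)$.
\end{thm}

\begin{proof}
There are isomorphisms $KGL^{\BM}_{2r,r}(Z)\cong G_0(Z)$, compatible with proper
direct images and with duality for regular $Z$; see \cite{Jin}. By
\eqref{eq:cofiber} and Lemma \ref{lem:chow}, the map
$\beta:kgl^{\BM}_{2w-2,w-1}(Z)\to kgl^{\BM}_{2w,w}(Z)$ is bijective for $w>r$.
Hence $kgl^{\BM}_{2r,r}(Z)\cong G_0(Z)$. Since $g_!\mathbf{1}_Z$ is compact,
Proposition \ref{prop:N} applies, and $\theta$ induces a map
\[
G_0(Z)\longrightarrow N^{\BM}_{2r,r}(Z)=\bigoplus\nolimits_{j}CH_j(Z)\oo A_{r-j}.
\]
Let $\tau_j^r$ be the coefficient of $u^{r-j}/T_{r-j}$. Then (a) holds because
$\theta$ is a map of spectra.

In (b), $x$ corresponds to $\beta^{r-q}x\cap[Z]_{MGL}$. As $\theta$ is
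$MGL$-linear, the image of this class is $u^{r-q}\theta(x)\Td_u(\cT_Z)\cap[Z]$.
Now apply Proposition \ref{prop:newton} and \eqref{eq:Tdu}.

By de Jong's theorem on alterations \cite{dJ}, $G_0(Z)\oo\Q$ is spanned by the
direct images of classes $[\cO_W]$, where $W$ is regular, projective over $Z$,
and of dimension at most $r$. So (c) follows from (a) and (b).
\end{proof}

\begin{cor}\label{cor:haution}
Let $Z$ be a scheme of finite type over a field, and let $\mathcal F$ be a
coherent sheaf on $Z$ whose support has dimension at most $r$. Then
$T_m\,\tau_{r-m}(\mathcal F)$ is the class of an integral cycle, for
$0\le m\le r$. In particular, if $Z$ is proper then it has a zero-cycle of
degree $T_r\cdot\chi(Z,\mathcal F)$.
\end{cor}

\begin{proof}
By Chow's lemma and d\'evissage \cite[Lemma 18.3]{Fu}, $[\mathcal F]$ is the
direct image of a class in $G_0(Z')$, for a proper map $Z'\to Z$ with $Z'$
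quasi-projective of dimension at most $r$. Apply Theorem \ref{thm:singular}(c)
to $Z'$. If $Z$ is proper, the degree of $\tau_0(\mathcal F)$ is
$\chi(Z,\mathcal F)$.
\end{proof}

\end{document}
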